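\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\Ch}{\mathbb C[\![\hbar]\!]}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Y}{\mathscr Y}
\newcommand{\hY}{\widehat{\mathscr Y}}
\newcommand{\Yi}{{}^\imath\mathscr Y}
\newcommand{\hYi}{{}^\imath\widehat{\mathscr Y}}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
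\newcommand{\rU}{\mathrm U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\bS}{\mathbf S}
\newcommand{\bR}{\mathbf R}
\newcommand{\bK}{\mathbf K}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sj}{\mathsf j}
\newcommand{\sT}{\mathsf T}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[A boundary Kohno--Drinfeld theorem]{Twisted Yangians and affine iquantum groups:\\ coideal structures and a boundary Kohno--Drinfeld theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two twisted Yangians of a simple Lie algebra define a system of rational boundary quantum Knizhnik--Zamolodchikov equations. For two involutions in generic position and a formal deformation parameter, we prove that the monodromy of this system, in any number of variables, is given by the universal R-matrix and the universal K-matrix of an affine quantum symmetric pair. Every twisted Yangian and every affine Satake diagram occurs, including diagrams with black nodes and diagrams of twisted type. The proof expresses the quasi K-matrix as an infinite product of rational K-matrices. It also gives an isomorphism between the completed affine iquantum group and the completed twisted Yangian which matches their coideal structures up to an explicit twist.
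\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Yangians and quantum loop algebras govern the rational and the trigonometric solutions of the Yang--Baxter equation. One passes from the second family to the first by degeneration. Passing back is a transcendental problem. Reshetikhin and Faddeev \cite{RF83} obtained trigonometric solutions by averaging rational ones over a lattice, which at the quantum level means taking an infinite ordered product. Such products are connection matrices of the rational quantum Knizhnik--Zamolodchikov (qKZ) equations \cite{FR92}, and Tarasov and Varchenko \cite{TV97} identified them with trigonometric R-matrices for $\mathfrak{sl}_2$. For an arbitrary simple Lie algebra $\g$, Gautam and Toledano Laredo constructed an algebra isomorphism between completions \cite{GTL13}, and proved a Kohno--Drinfeld theorem for the Drinfeld coproduct and the abelian qKZ equations \cite{GTL17}.

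In the presence of a boundary, the corresponding objects are twisted Yangians \cite{Ols92,Mac02,BR17} and affine iquantum groups \cite{Let02,Kol14}. Both are coideal subalgebras, and both have universal K-matrices. For iquantum groups these were constructed by Bao--Wang, Balagovi\'c--Kolb and Appel--Vlaar \cite{BW18,BK19,AV22,AV25}, and for twisted Yangians by Regelskis \cite{Reg26}. In split and quasi-split types, the current presentations of the two algebras are related by degeneration \cite{LWZ25,LZ24}. Lu \cite{Lu26a} and Huang--Lu \cite{HL26} then realized the degenerate algebras as coideal subalgebras of Yangians, and Lu \cite{Lu26b} classified all such subalgebras. Degeneration retains only the associated graded algebra. It does not recover the iquantum group, its coaction or its K-matrix.

The purpose of this paper is to recover all three. The input is a pair of twisted Yangians, for involutions $\theta$ and $\theta'$ of $\g$, which we place at the points $0$ and $-\frac12$ of the spectral line. The reflections in these points generate an infinite dihedral group. Its translation subgroup singles out a possibly twisted loop algebra, on which either reflection acts as an involution of the second kind. This gives an affine Satake diagram, and every such diagram is obtained.

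Our first main result, Theorem~\ref{thm:coideal}, quantizes this construction. Reflect the two rational K-matrices repeatedly, so that there is one, $K^{[m]}(u)$, at each point $m/2$. We prove that
\[
\lim_{N\to\infty}N^{-\hbar\kappa}\,K^{[N]}(u)\cdots K^{[-N]}(u)\,N^{\hbar\kappa}=q^{\kappa}\,\Upsilon(u),\qquad q=e^{\pi\ii\hbar},
\]
where $\Upsilon$ is the quasi K-matrix of an affine iquantum group $\Ui$ and $\kappa$ is an explicit quadratic element. Half of this product conjugates the completion of $\Ui$ onto the completed twisted Yangian, and the two coactions then differ by an explicit twist. Thus the two algebras have equivalent module categories over the Yangian.

Our second main result, Theorem~\ref{thm:KD}, computes the monodromy of Cherednik's rational boundary qKZ equations \cite{Che92} in $n$ variables. The connection matrices between adjacent Weyl chambers are the universal R-matrix of the quantum loop algebra and the universal K-matrix $q^\kappa\Upsilon$.

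Both results need the analogous statement without boundary, for the standard coproduct and the full R-matrix (Theorem~\ref{thm:bulk}). This is expected from the works cited above, and we include a proof because we know no reference. Our results have two restrictions: $\hbar$ is formal, as in Drinfeld's theorem \cite{Dri90}, and the two involutions are in generic relative position. The parameters of $\Ui$ are produced by the construction, and we do not compute them in closed form.

The closest earlier boundary results known to us are the following. For differential equations and quantum symmetric pairs of finite type, a Kohno--Drinfeld theorem was proved in \cite{DNTY23}, and Xu \cite{Xu20} obtained solutions of the reflection equation from Stokes matrices. Stokman \cite{Sto15} computed the elliptic connection matrices of the trigonometric boundary qKZ equations of the spin-$\frac12$ chain. Meromorphic abelian K-matrices were constructed in \cite{ALPV26}.

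The proof is uniform and does not use current presentations. As in \cite{GTL17}, a canonical solution of a difference equation serves as a twist. An asymptotic lemma gives the coproducts of the infinite products, and we read off the generators of $\Ui$ from the lowest Fourier coefficients. In this way we reach the coproduct formula of \cite{BK19} first and deduce the intertwining property from it.

The paper is organized as follows. Section~\ref{sec:pre} fixes conventions and characterizes a twisted Yangian by its K-matrix. Section~\ref{sec:main} states the main results, which are proved in Sections~\ref{sec:bulk}--\ref{sec:KD}. Appendix~\ref{app:prod} contains the estimates for infinite products. Appendix~\ref{app:id} constructs the rational K-matrix for the identity involution.

\section{Yangians, twisted Yangians and iquantum groups}\label{sec:pre}

Let $\g$ be a complex simple Lie algebra with Killing form $(\cdot,\cdot)$ and Casimir tensor $\Omega$. The identity counts as an involution of $\g$. We write $\mu$ for multiplication and $\ii=\sqrt{-1}$. Numerical subscripts indicate tensor factors, and $x_{12,3}=(\Delta\otimes\id)(x)$, $x_{1,23}=(\id\otimes\Delta)(x)$.

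\subsection{Yangians}
The Yangian $\Y$ is a graded Hopf algebra over $\bC[\hbar]$, generated by primitive elements $x\in\g$ and by elements $J(x)$, with $\deg\hbar=\deg J(x)=1$ and
\[
\Delta(J(x))=J(x)\otimes1+1\otimes J(x)+\tfrac{\hbar}{2}[x\otimes1,\Omega].
\]
It is free over $\bC[\hbar]$, and $\Y/\hbar\Y=\rU(\g[z])$. Let $\hY=\prod_d\Y_d$. Tensor products involving $\hY$ are completed by degree. A bar denotes reduction modulo $\hbar$, and the \emph{leading term} of $y\ne0$ is the reduction of $\hbar^{-n}y$ with $n$ maximal. A submodule $N$ is \emph{saturated} if $\hbar y\in N$ implies $y\in N$.

Let $\partial$ be the derivation with $\partial x=0$ and $\partial J(x)=x$, and put $\sigma_u=e^{u\partial}$. The group $\operatorname{Aut}(\g)$ acts on $\Y$. An involution $\theta$ of $\g$ also defines an algebra involution
\[
\psi=\psi_\theta:\quad x\mapsto\theta x,\qquad J(x)\mapsto-J(\theta x),
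\]
which reverses the coproduct and anticommutes with $\partial$. It reduces to $\check\theta:x(z)\mapsto\theta x(-z)$. Put $\fs=\g[z]^{\check\theta}$.

The universal R-matrix $\cR(u)\in\Y^{\otimes2}[\![u^{-1}]\!]$ satisfies the following; see \cite{Dri85} and \cite[\S7]{GTLW21}:
\begin{gather}
\cR(u)\,(\sigma_u\otimes\id)\Delta(y)=(\sigma_u\otimes\id)\Delta^{\rm op}(y)\,\cR(u),\label{R1}\\
(\Delta\otimes\id)\cR=\cR_{13}\cR_{23},\qquad \cR_{21}(-u)=\cR(u)^{-1},\qquad(\sigma_a\otimes\sigma_b)\cR(u)=\cR(u+a-b),\label{R2}\\
\cR(u)\equiv1+\frac{\hbar\,\Omega}{u+z_1-z_2}\pmod{\hbar^2}.\label{R3}
\end{gather}
The coefficient of $u^{-d}$ has degree $d$. By its uniqueness, $\cR$ is invariant under $\operatorname{Aut}(\g)$ and $(\psi\otimes\psi)\cR=\cR_{21}$. Hence $\cR^\psi(u):=(\psi\otimes\id)\cR(-u)$ is symmetric in its tensor factors.

We call a function with values in $\hY^{\otimes n}$ meromorphic if each homogeneous component is a meromorphic function with values in a finite-dimensional space. Limits and estimates are also taken degree by degree. In this sense $\cR(u)$ is meromorphic, with its only pole at $0$. Laurent expansions at $0$ lie in the ring $\prod_d(\Y^{\otimes n})_d(\!(u)\!)$, where \eqref{R1} holds for all $y\in\hY$. A function $f(u_1,\dots,u_n)$ is \emph{covariant} if $\partial f/\partial u_a=\partial_af$ for all $a$. If it is also holomorphic at $0$, its Taylor series is $(\sigma_{u_1}\otimes\dots\otimes\sigma_{u_n})f(0)$.

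By symmetrization we identify $\rU(\g[z])$, as a coalgebra and an adjoint module, with $\bigoplus_dS^d(\g[z])$, and we view $S^d(\g[z])$ inside $\g^{\otimes d}[z_1,\dots,z_d]$.

\begin{lem}\label{lem:inv}
The only $\fs$-invariants in $\rU(\g[z])^{\otimes n}$ are the scalars, and $(\rU(\g[z])/\rU(\fs))\otimes\rU(\g[z])$ has no nonzero $\fs$-invariants. The same holds after completion.
\end{lem}
\begin{proof}
The subalgebra $\fs$ has an $\fs$-stable complement in $\g[z]$. So, apart from the scalars in the first case, these modules are direct sums of submodules of the spaces $\g^{\otimes d}[z_1,\dots,z_d]$ with $d\ge1$. At a point where the $z_a^2$ are distinct and nonzero, $\fs$ evaluates onto $\g^{\oplus d}$, which has no invariants in $\g^{\otimes d}$. The last assertion holds because $\fs$ is graded.
\end{proof}

\subsection{Twisted Yangians}
Put $\fk=\g^\theta$ and $\Omega^\theta=(\theta\otimes\id)\Omega$, and let $\zeta$ be an element of the center of $\fk$.

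\begin{prop}\label{prop:K}
There is a series $\cK(u)=1+\sum_{d\ge1}\mathsf k_du^{-d}$, with $\mathsf k_d\in\hbar\Y_{d-1}$ and $\mathsf k_1=-\hbar(\frac14\mu(\Omega^\theta)+2\zeta)$, such that
\begin{equation}\label{K}
\Delta(\cK(u))=\cK_2(u)\cR^\psi(2u)\cK_1(u),\qquad\sigma_a\cK(u)=\cK(u+a),\qquad\psi(\cK(-u))=\cK(u)^{-1}.
\end{equation}
\end{prop}
\begin{proof}
At $\hbar=1$, such a series is given by \cite[Theorem~1.1, Proposition~3.4]{Reg26} if $\theta\ne\id$, and by Appendix~\ref{app:id} if $\theta=\id$. To restore $\hbar$ we show by induction that $\mathsf k_d$ has filtration degree less than $d$. By \eqref{K} and \eqref{R3}, this holds for $\Delta\mathsf k_d-\mathsf k_d\otimes1-1\otimes\mathsf k_d$. So if $\mathsf k_d$ had degree $r\ge d$, its symbol would be a primitive element $xz^r$. This contradicts $\partial\mathsf k_d=(1-d)\mathsf k_{d-1}$.
\end{proof}

From \eqref{R1} and \eqref{K} one obtains the reflection equation
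\begin{equation}\label{RE}
\cR(u_1-u_2)\cK_2(u_2)\cR^\psi(u_1+u_2)\cK_1(u_1)=\cK_1(u_1)\cR^\psi(u_1+u_2)\cK_2(u_2)\cR(u_1-u_2).
\end{equation}
Let $\Yi$ be the set of $b\in\Y$ such that
\begin{equation}\label{eq:equalizer}
\cK(u)\,\sigma_u(b)=\sigma_u\psi(b)\,\cK(u).
\end{equation}
The equation is homogeneous when $\deg u=1$. So $\Yi$ is a graded saturated subalgebra, and its completion $\hYi$ is the set of solutions of \eqref{eq:equalizer} in $\hY$.

\begin{lem}\label{lem:Yi}
The algebra $\Yi$ is a right coideal subalgebra of $\Y$ with reduction $\rU(\fs)$. If $\theta\neq\id$, it is generated by $\fk$ and the elements
\begin{equation}\label{eq:gens}
J(y)-\tfrac\hbar4[y,C_\fk]+\hbar[\zeta,y]\qquad(\theta y=-y),
\end{equation}
where $C_\fk$ is the Casimir element of $\fk$.
\end{lem}

Thus for $\theta\ne\id$, $\Yi$ is the twisted Yangian with central correction of \cite{HL26}. By \cite[Theorems~A and~B]{Lu26b}, every twisted Yangian is a spectral shift of one of the algebras $\Yi$.

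\begin{proof}
Let $B$ be the subalgebra generated by the first tensor components of the coefficients of $\hbar^{-1}(\cR^\psi(u)\cK_2(u)\cR(-u)-1)$. It lies in $\Yi$ by \eqref{RE}, it is a right coideal by \eqref{R2}, and its reduction is $\rU(\fs)$ by \eqref{R3}.

Let $b\in\Yi$, and let $p\in S^d(\g[z])$, $d\ge1$, be the top component of $\bar b$. We claim that $p\in S^d(\fs)$. By \eqref{K}, $\cK\equiv1+\hbar k(u)$ modulo $\hbar^2$, where $k(u)$ is $-\frac12\mu\big(\Omega^\theta/(2u+z_1+z_2)\big)$ plus a primitive series. By \eqref{eq:equalizer}, $[k(u),\sigma_u\bar b]$ is a polynomial in $u$. Its component in $S^{d+1}$ is a nonzero multiple of the expansion at $u=\infty$ of $f(z_0+u,\dots,z_d+u)$, where
\[
f=\sum_{a\ne a'}\frac{[\Omega^\theta_{aa'},p_{\hat a}]}{z_a+z_{a'}}
\]
and $p_{\hat a}$ is $p$ placed in the positions other than $a$. Hence $f$ is a polynomial, and $[\Omega^\theta_{01},p_{\hat0}+p_{\hat1}]$ vanishes on $z_0+z_1=0$. Now $[\Omega^\theta,1\otimes x]=-[\Omega^\theta,\theta x\otimes1]$, and $\g$ has trivial center. So $p$ is $\check\theta$-invariant in its first position, and by symmetry in all positions. This proves the claim.

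Subtracting elements of $B$, and using induction on $d$ and then on the degree, we get $\Yi=B$. The same induction applies to any graded subalgebra of $\Yi$ with reduction $\rU(\fs)$. The algebra generated by $\fk$ and \eqref{eq:gens} is such a subalgebra, since its generators satisfy \eqref{eq:equalizer} by \cite[Theorem~1.1]{Reg26}.
\end{proof}

\subsection{Pairs of involutions}
Let $\theta,\theta'$ be involutions of $\g$. Put $g=\theta'\theta$ and $\fl=\g^g$. Note that $\theta g\theta=g^{-1}$.

\begin{dfn}
The pair $(\theta,\theta')$ is \emph{generic} if $g$ is semisimple with eigenvalues of modulus one, and $\theta$ acts trivially on $[\fl,\fl]$.
\end{dfn}

Fix a generic pair. Then $\fl=\fm\oplus\fa$, where $\fm=\fl^\theta$ and the $(-1)$-eigenspace $\fa$ is central in $\fl$. Let $t=t_\fm+t_\fa$ be the component of $\Omega$ in $\fl\otimes\fl$, and put $t^\theta=t_\fm-t_\fa$. Choose a Cartan subalgebra $\h$ of $\fl$ and a positive system for $\fl$. Let $\Omega_0$ be the component of $\Omega$ in $\h\otimes\h$. Define
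\[
\cL=\bigoplus_{\nu\in\mathbb R}\big\{xe^{2\pi\ii\nu z}\ \big|\ x\in\g,\ gx=e^{-2\pi\ii\nu}x\big\}\subset\g[\![z]\!].
\]
Up to conjugacy, $g$ is the product of a diagram automorphism and a commuting inner automorphism $e^{2\pi\ii\ad\lambda}$ with $\lambda$ real. Hence $\cL$ is a derived affine Kac--Moody algebra modulo its center \cite[Chapters~7--8]{Kac90}.

Let $\beta=(\bar\beta,\nu)\in\h^*\times\mathbb R$, and write $\nu=\nu(\beta)$. We say that $y\in\hY$ has \emph{weight} $\beta$, and write $y\in\hY_\beta$, if
\[
[h,y]=\bar\beta(h)y\quad(h\in\h),\qquad\partial y=2\pi\ii\nu y,\qquad gy=e^{-2\pi\ii\nu}y.
\]
The primitive elements of $\hY/\hbar\hY$ form $\g[\![z]\!]$, and those of weight $\beta$ form the root space $\cL_\beta$. Therefore
\begin{equation}\label{prim}
\text{if a nonzero element of $\hY_\beta$ has primitive leading term, then $\cL_\beta\ne0$.}
\end{equation}

Call a root of $\cL$ positive if $\nu>0$ or if it is a positive root of $\fl$. Let $\alpha_i$ ($i\in I$) be the simple roots, $Q_+$ the monoid they generate, and $\cL^+$ the positive part of $\cL$. Note that $\cL^+$ is dense in $\g[\![z]\!]$. The set $X=\{i\mid\nu(\alpha_i)=0\}$ is the Dynkin diagram of $\fl$; let $w_X$ be the longest element of its Weyl group. The involution $\check\theta$ preserves $\cL$, fixes $[\fl,\fl]$ pointwise and changes the sign of $\nu$. So it acts on the roots by $\theta=-w_X\tau$ for a diagram involution $\tau$, and $(X,\tau)$ is its Satake diagram. We have $\gamma-\theta\gamma\in Q_+$ for all $\gamma\in Q_+$.

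\begin{lem}
Any pair of involutions becomes generic after conjugating $\theta'$. Every Satake diagram of affine type comes from a generic pair.
\end{lem}
\begin{proof}
We may assume that $\theta$ and $\theta'$ preserve a compact form $\mathfrak u$. Let $\fa_0$ be a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$ on $\mathfrak u^g$, and let $a\in\fa_0$ be small and generic. Conjugating $\theta'$ by $e^{\ad a}$ replaces $g$ by $e^{2\ad a}g$ and $\fl$ by the centralizer of $\fa_0$ in $\fl$. The new pair is generic.

An affine Satake diagram $(X,\tau)$ defines an involution $\vartheta$ of a loop algebra \cite[\S2]{Kol14}. Give $\alpha_i$ degree $0$ for $i\in X$ and a fixed positive degree otherwise. By \cite[Theorem~8.5]{Kac90}, this graded loop algebra is $\cL$ for some $g$ of finite order. The involution $\vartheta$ reverses the grading. After a translation of $z$, it therefore acts on the centroid $\bC[e^{\pm2\pi\ii z}]$ by $z\mapsto-z$. Then it induces an involution $\theta$ of $\cL/(e^{2\pi\ii z}-1)\cL=\g$, and $\vartheta=\check\theta$. Take $\theta'=g\theta$.
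\end{proof}

\subsection{Affine iquantum groups}
Put $q=e^{\pi\ii\hbar}$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Let $k_\beta=q^{h_\beta}$, where $h_\beta\in\h$ is dual to $\bar\beta$, and let $k_i=k_{\alpha_i}$. The quantum loop algebra $\U$ is the $\hbar$-adically complete algebra generated by $\h$ and $E_i,F_i$ ($i\in I$), with the Drinfeld--Jimbo relations and
\begin{equation}\label{DJ}
\Delta(E_i)=E_i\otimes1+k_i\otimes E_i,\qquad\Delta(F_i)=F_i\otimes k_i^{-1}+1\otimes F_i.
\end{equation}
Its reduction is $\rU(\cL)$. Let $\mathfrak I$ be the kernel of the map $\U\to\rU(\g)$ given by $\hbar=0$, $z=0$.

The universal R-matrix of $\U$ is $q^{\Omega_0}\sum_{\beta\in Q_+}\Theta_\beta$, where $\Theta_\beta\in\U^-_{-\beta}\otimes\U^+_\beta$, $\Theta_0=1$ and
\begin{equation}\label{Theta}
[E_i\otimes1,\Theta_\beta]=\Theta_{\beta-\alpha_i}(k_i\otimes E_i)-(k_i^{-1}\otimes E_i)\Theta_{\beta-\alpha_i};
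\end{equation}
see \cite[Chapter~4]{Lus93}. The skew derivations $r_i,{}_ir$ of $\U^+$ satisfy
\begin{equation}\label{ri}
\Delta(x)=x\otimes1+\sum_ir_i(x)k_i\otimes E_i+\cdots,\qquad[x,F_i]=\frac{r_i(x)k_i-k_i^{-1}\,{}_ir(x)}{q_i-q_i^{-1}}.
\end{equation}
Each $r_j$ commutes with each ${}_ir$, and $\ker r_j$ is a subalgebra. An element of nonzero weight killed by all $r_i$, or by all ${}_ir$, is zero \cite[1.2.15, 3.1.5--6]{Lus93}.

For $i\notin X$ put $Z_i=T_{w_X}(E_{\tau i})\in\U^+_{-\theta\alpha_i}$, where $T_j$ is Lusztig's automorphism $T''_{j,1}$. Let $\Ui$ be the closed subalgebra generated by $\h\cap\fm$, the $E_j,F_j$ with $j\in X$, and
\begin{equation}\label{Bi}
B_i=F_i+c_iZ_ik_i^{-1}+\varsigma_ik_i^{-1}\qquad(i\notin X),
\end{equation}
where $c_i\in\Ch^\times$ and $\varsigma_i\in\Ch$. It is a right coideal for all values of the parameters, by the computation in \cite[Proposition~5.2]{Kol14}. We call $\Ui$ an \emph{affine iquantum group} if it is saturated with reduction $\rU(\cL^{\check\theta})$. This is the flatness that the usual conditions on the parameters ensure.

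The \emph{quasi K-matrix} is the series $\Upsilon=\sum_{\beta\in Q_+}\Upsilon_\beta$, with $\Upsilon_\beta\in\U^+_\beta$ and $\Upsilon_0=1$, such that
\begin{equation}\label{quasiK}
\Upsilon F_j=F_j\Upsilon\quad(j\in X),\qquad\Upsilon B_i\in(F_i+\U^+k_i)\Upsilon\quad(i\notin X).
\end{equation}
It is unique, because \eqref{ri} and \eqref{quasiK} determine all ${}_ir(\Upsilon_\beta)$ recursively. It is the inverse of the intertwiner used in \cite{BW18,BK19}. Universal K-matrices are obtained from $\Upsilon$ by gauge transformations \cite{AV22,AV25}.

\section{Main results}\label{sec:main}

\subsection{Infinite products}
Fix a generic pair $(\theta,\theta')$ and central parameters $\zeta,\zeta'$. Let $\cK,\cK'$ be the corresponding K-matrices, and let $\Yi$ be the twisted Yangian of $\cK$. For $m\in\mathbb Z$ put $\theta_m=\theta g^m$ and $\psi_m=\psi_{\theta_m}$, so that $\theta_{-1}=\theta'$. Define a K-matrix $\cK^{(m)}$ for $\theta_m$ by
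\[
\cK^{(0)}=\cK,\qquad\cK^{(-1)}=\cK',\qquad\cK^{(m-2)}=g(\cK^{(m)}).
\]
Let $\operatorname{pr}_\fl:\g\to\fl$ be the orthogonal projection, and set
\[
R^{[m]}(u)=(g^m\otimes\id)\cR(u+m),\qquad K^{[m]}(u)=\cK^{(m)}(u-\tfrac m2),\qquad\kappa=\tfrac12\mu(t^\theta)+2\operatorname{pr}_\fl(\zeta+\zeta').
\]
The element $\kappa$ is central in $\rU(\fl)$ and fixed by $\theta$, and $\Delta\kappa=\kappa_1+\kappa_2+t^\theta$. Define
\begin{align*}
\sJ(u)&=\lim_{N\to\infty}R^{[-1]}\cdots R^{[-N]}N^{\hbar t},&\bS(u)&=\lim_{N\to\infty}N^{-\hbar t}R^{[N]}\cdots R^{[-N]}N^{\hbar t},\\
\sj(u)&=\lim_{N\to\infty}K^{[-1]}\cdots K^{[-N]}N^{\hbar\kappa},&\bK(u)&=\lim_{N\to\infty}N^{-\hbar\kappa}K^{[N]}\cdots K^{[-N]}N^{\hbar\kappa}.
\end{align*}
In the language of Appendix~\ref{app:prod}, $R^{[m]}$ and $K^{[m]}$ are families in the variables $m+u$ and $m-2u$, with residues $\hbar t$ and $\hbar\kappa$. So the limits exist and are meromorphic by Lemma~\ref{lem:prod}, and $\sJ,\sj$ are holomorphic at $0$. All four are congruent to $1$ modulo $\hbar$.

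Black nodes require one more ingredient. Let $\Phi(A,B)=G_1^{-1}G_0$, where $G_0\sim x^A$ and $G_1\sim(1-x)^B$ solve $G'=(\frac Ax+\frac B{x-1})G$ on $(0,1)$. Put $\Phi_{abc}=\Phi(\hbar t_{ab},\hbar t_{bc})$. Drinfeld's theorem (\cite{Dri90}, \cite[\S XIX.4]{Kas95}) gives an identification of the quantum group of $\fl$ with $\rU(\fl)[\![\hbar]\!]$, equal to the identity on $\h$ and modulo $\hbar$, and a counital element $\cF\in1+\hbar\rU([\fl,\fl])^{\otimes2}[\![\hbar]\!]$ of weight zero, such that
\begin{equation}\label{Drinfeld}
\Phi_{123}\,\cF_{12,3}\cF_{12}=\cF_{1,23}\cF_{23},\qquad\cF_{21}^{-1}q^t\cF=q^{\Omega_0}\Theta_X.
\end{equation}
Here $q^{\Omega_0}\Theta_X$ is the R-matrix of that quantum group. If $X=\varnothing$, then $\cF=1$. Put
\[
\cJ=\sJ(0)\cF,\qquad\bR(u)=\cF_{21}^{-1}\bS(u)\cF,\qquad\sj=\sj(0).
\]

\begin{thm}\label{thm:bulk}
There is an injective algebra homomorphism $\varphi:\U\to\hY$, reducing to the map induced by $\cL\subset\g[\![z]\!]$, with the following properties.
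\begin{enumerate}
\item It induces an isomorphism $\varprojlim\U/\mathfrak I^d\to\hY$.
\item We have $\cJ_{12,3}\cJ_{12}=\cJ_{1,23}\cJ_{23}$ and $\Delta\varphi(x)=\cJ\,(\varphi\otimes\varphi)\Delta(x)\,\cJ^{-1}$.
\item For $\operatorname{Im}u<0$, we have $\bR(u)=q^{\Omega_0}\sum_\beta(\varphi\otimes\varphi)(\Theta_\beta)\,e^{-2\pi\ii\nu(\beta)u}$.
\end{enumerate}
\end{thm}

\subsection{Coideal structures}

\begin{thm}\label{thm:coideal}
Put $\varphi^\imath=\Ad(\sj)\circ\varphi$. Then $\Ui:=(\varphi^\imath)^{-1}(\hYi)$ is an affine iquantum group with Satake diagram $(X,\tau)$, and the following hold.
\begin{enumerate}
\item The map $\varphi^\imath$ induces an isomorphism $\varprojlim\Ui/(\Ui\cap\mathfrak I^d)\to\hYi$.
\item The element $\cG=\Delta(\sj)\,\cJ\,(\sj^{-1}\otimes1)$ lies in $\hYi\otimes\hY$. It satisfies $\cG_{12,3}\cG_{12}=\cG_{1,23}\cJ_{23}$ and
\[
\Delta\varphi^\imath(b)=\cG\,(\varphi^\imath\otimes\varphi)\Delta(b)\,\cG^{-1}\qquad(b\in\Ui).
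\]
\item Let $\Upsilon$ be the quasi K-matrix of $\Ui$. For $\operatorname{Im}u>0$, we have
\[
\bK(u)=q^\kappa\sum_\beta\varphi(\Upsilon_\beta)\,e^{2\pi\ii\nu(\beta)u}.
\]
\end{enumerate}
\end{thm}

Consider modules which are free of finite rank over $\Ch$ and continuous. Here $\Y$ and $\Yi$ carry the degree topology, and $\U$ and $\Ui$ carry the topology defined by the ideals $\mathfrak I^d$. For example, every finite-dimensional module $M$ over $\Y$ or $\Yi$ at $\hbar=1$ gives such a module $M[\![\hbar]\!]$, on which an element of degree $d$ acts with an extra factor $\hbar^d$. Parts (1) and (2) of the two theorems give the following.

\begin{cor}
Pullback along $\varphi$, with tensor structure $\cJ$, is a monoidal equivalence from $\Y$-modules to $\U$-modules. Pullback along $\varphi^\imath$, with module structure $\cG$, is a compatible equivalence of module categories from $\Yi$-modules to $\Ui$-modules.
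\end{cor}

\subsection{Monodromy of the boundary qKZ equations}
Consider meromorphic functions $f(u_1,\dots,u_n)$ with values in $\hY^{\otimes n}$. For $1\le a<n$, let $s_a$ exchange the variables and the tensor factors numbered $a$ and $a+1$. Let $\rho_a^{[m]}$ replace $u_a$ by $m-u_a$ and apply $\psi_m$ to the $a$-th factor. Put $s_0=\rho_1^{[0]}$ and $s_n=\rho_n^{[-1]}$. Then $s_0,\dots,s_n$ generate the affine Weyl group of type $\mathsf C_n$. Its translation subgroup is generated by
\[
\sT_a=\rho_a^{[-1]}\rho_a^{[0]},\qquad(\sT_af)(u)=g_a\big(f(\dots,u_a+1,\dots)\big).
\]
Following Cherednik \cite{Che92}, set
\[
\nabla_0f=s_0\big(K_1^{[0]}f\big),\qquad\nabla_af=s_a\big(\cR_{a,a+1}(u_a-u_{a+1})f\big),\qquad\nabla_nf=s_n\big((K_n^{[-1]})^{-1}f\big).
\]
Here and below, a K-matrix in the $a$-th factor has argument $u_a$. By unitarity, the Yang--Baxter equation and \eqref{RE}, these operators define an action $\nabla$ of the affine Weyl group. The \emph{boundary qKZ equations} are
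\begin{equation}\label{bqKZ}
\nabla(\sT_a)\Psi=\Psi\qquad(1\le a\le n).
\end{equation}
For $n=1$ this reads $\sT_1^{-1}\Psi=K^{[1]}K^{[0]}\Psi$.

\begin{thm}\label{thm:KD}
The equations \eqref{bqKZ} have an invertible meromorphic solution $\Psi$ such that, on the chamber $0<\operatorname{Re}u_1<\dots<\operatorname{Re}u_n$, each homogeneous component of $\Psi^{\pm1}$ is holomorphic and bounded by a power of $\log(2+|u|)$. These properties determine $\Psi$ up to a constant right factor. For a suitable choice of this factor,
\begin{equation}\label{mono}
(\nabla_0\Psi)^{-1}\Psi=\bK_1(u_1),\qquad(\nabla_a\Psi)^{-1}\Psi=\bR_{a,a+1}(u_a-u_{a+1})\quad(1\le a<n).
\end{equation}
\end{thm}

The functions $\nabla_0\Psi,\dots,\nabla_{n-1}\Psi$ are the solutions attached to the adjacent chambers. So \eqref{mono}, together with part (3) of Theorems~\ref{thm:bulk} and~\ref{thm:coideal}, expresses all connection matrices of \eqref{bqKZ} through the universal R-matrix and K-matrix of $(\U,\Ui)$.

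\section{Proof of Theorem \ref{thm:bulk}}\label{sec:bulk}

Put $\Delta'=\Ad(\cJ^{-1})\circ\Delta$. This algebra homomorphism preserves weights and reduces to $\Delta$ modulo $\hbar$. Every $R^{[m]}$ commutes with $\Delta(\fl)$, and so do $\sJ$ and $\bS$.

\subsection{The coproduct of $\bR$}
\begin{lem}\label{lem:cabling}
We have $(\Delta'\otimes\id)\bR=\bR_{13}\bR_{23}$ and $(\id\otimes\Delta')\bR=\bR_{13}\bR_{12}$.
\end{lem}
\begin{proof}
Let $P_M$ be the regularized product over $m$ of $R_{13}^{[m+M]}(u)R_{23}^{[m]}(u)$, so that $P_0=(\Delta\otimes\id)\bS$. For $M\neq0$, the Yang--Baxter equation shows that conjugation by $R_{12}^{[M]}(0)$ reverses each of these pairs. Regrouping the factors changes a truncated product only by terms $1+O(N^{-1})$ at its ends. Hence $P_{M+1}=\Ad(R_{12}^{[M]}(0))P_M$, and
\[
P_0=\Ad\big(R^{[-1]}_{12}(0)\cdots R^{[-M]}_{12}(0)\big)P_{-M}.
\]
Apply Lemma~\ref{lem:prod}(3) to $P_{-M}$, with residues $\hbar t_{23}$ at $0$ and $\hbar t_{13}$ at $1$. The element $t_{12}+t_{13}+t_{23}$ commutes with all $t_{ab}$. Using the coordinates $1/x$, $x$ and $x/(x-1)$, we find that the connection matrices on $(1,\infty)$, $(0,1)$ and $(-\infty,0)$ are $\Phi_{312}$, $\Phi_{132}^{-1}$ and $\Phi_{123}$. Also $\bS_{13}$ commutes with $t_{12}+t_{23}$, and $\bS_{23}$ with $t_{12}+t_{13}$. Therefore
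\[
P_{-M}\approx\Ad(M^{\hbar t_{12}})\big(\Phi_{312}\bS_{13}\Phi_{132}^{-1}\bS_{23}\Phi_{123}\big).
\]
Letting $M\to\infty$ gives $\Ad(\sJ_{12}(0)^{-1})(\Delta\otimes\id)\bS=\Phi_{312}\bS_{13}\Phi_{132}^{-1}\bS_{23}\Phi_{123}$. Substituting \eqref{Drinfeld} for the three associators yields the first identity. The second follows from $\bR_{21}(-u)=\bR(u)^{-1}$.
\end{proof}

By \eqref{R2} we have
\begin{equation}\label{Sfactor}
\bS(u)=\sJ_{21}(-u)^{-1}\cR(u)\sJ(u),
\end{equation}
and $\sJ(u_1-u_2)$ is covariant. So \eqref{R1} gives the identity of Laurent expansions
\begin{equation}\label{Rint}
\bR(u)\,(\sigma_u\otimes\id)\Delta'(y)=(\sigma_u\otimes\id)\Delta'^{\,\rm op}(y)\,\bR(u)\qquad(y\in\hY).
\end{equation}

\subsection{Fourier coefficients}
The function $\bS(u_1-u_2)$ is covariant and invariant under $\sT_1$ and $\sT_2$. By Lemma~\ref{lem:prod}(2), $\bS(u)\to q^t$ as $\operatorname{Im}u\to-\infty$. Hence for $\operatorname{Im}u<0$ there is a Fourier expansion
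\[
\bR(u)=q^{\Omega_0}\sum_{\nu(\beta)\ge0}\Theta'_\beta\,e^{-2\pi\ii\nu(\beta)u},\qquad\Theta'_\beta\in\hY_{-\beta}\otimes\hY_\beta.
\]
By \eqref{Drinfeld}, the terms with $\nu(\beta)=0$ sum to $\Theta_X$. In particular $\Theta'_0=1$, and all other $\Theta'_\beta$ are divisible by $\hbar$. Lemma~\ref{lem:cabling} becomes
\begin{equation}\label{cab}
\begin{split}
(\id\otimes\Delta')\Theta'_\beta&=\sum_{\gamma+\gamma'=\beta}(1\otimes k_\gamma\otimes1)(\Theta'_\gamma)_{13}(\Theta'_{\gamma'})_{12},\\
(\Delta'\otimes\id)\Theta'_\beta&=\sum_{\gamma+\gamma'=\beta}(1\otimes k_\gamma^{-1}\otimes1)(\Theta'_\gamma)_{13}(\Theta'_{\gamma'})_{23},
\end{split}
\end{equation}
where the sums are finite in each degree.

We claim that $\Theta'_\beta=0$ for $\beta\notin Q_+$. Otherwise choose $\beta\notin Q_+$ with $\Theta'_\beta$ of least $\hbar$-adic valuation; then $\nu(\beta)>0$. In each term of \eqref{cab}, one of $\gamma,\gamma'$ lies outside $Q_+$. So the terms with $\gamma,\gamma'\ne0$ have larger valuation, and the leading term of $\Theta'_\beta$ is primitive in its second factor. By \eqref{prim}, $\beta$ is a root. Since $\nu(\beta)>0$, it lies in $Q_+$, a contradiction.

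By \eqref{R3}, the reduction of $\hbar^{-1}(\bS-1)$ is $\sum_m(g^m\otimes\id)\Omega/(u+m+z_1-z_2)$, summed symmetrically. For $0\le a<1$ and $\operatorname{Im}u<0$,
\[
\sum_m\frac{e^{2\pi\ii am}}{u+m}=2\pi\ii\sum_{\nu\in a+\mathbb Z_{\ge0}}e^{-2\pi\ii\nu u},
\]
where a term with $\nu=0$ is halved. Hence for $i\notin X$, $\hbar^{-1}\Theta'_{\alpha_i}$ reduces to a nonzero element of the line $\cL_{-\alpha_i}\otimes\cL_{\alpha_i}$. For $i\in X$ the same follows from \eqref{Drinfeld}.

By \eqref{cab} and the claim, the tensor components of $\Theta'_{\alpha_i}$ have the coproducts \eqref{DJ} with respect to $\Delta'$. So there are $E_i\in\hY_{\alpha_i}$ and $F_i\in\hY_{-\alpha_i}$ with these coproducts and with nonzero reductions. For any $c\in\Ch$, the leading term of $\Theta'_{\alpha_i}-cF_i\otimes E_i$ is primitive in both factors, hence proportional to $\bar F_i\otimes\bar E_i$. By successive approximation and a rescaling of $F_i$ we obtain
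\[
\Theta'_{\alpha_i}=(q_i-q_i^{-1})F_i\otimes E_i.
\]
We normalize $\bar E_i$ to be the Chevalley generator of $\cL$. For $i\in X$ we take the generators of the quantum group of $\fl$.

\subsection{Completing the proof}
For $y=E_i$, \eqref{Rint} is an identity of meromorphic functions. Its Fourier coefficients say that the $\Theta'_\beta$ satisfy \eqref{Theta}. The case $\beta=\alpha_j$ gives $[E_i,F_j]=\delta_{ij}(k_i-k_i^{-1})/(q_i-q_i^{-1})$. The quantum Serre elements are skew-primitive as a formal consequence of \eqref{DJ}. Their weights are not roots, so they vanish by \eqref{prim}. This defines $\varphi$, and $\Delta'\varphi=(\varphi\otimes\varphi)\Delta$.

The reduction of $\varphi$ is injective, because $S^d(\cL)$ embeds in $\g^{\otimes d}[\![z_1,\dots,z_d]\!]$, and it has dense image. So $\varphi$ is injective with dense image, and $\varphi(\U)$ and each $\varphi(\U^+_\beta)$ are saturated.

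Since $\cL$ is perfect, $(e^{2\pi\ii z}-1)^d\cL$ lies in the reduction of $\mathfrak I^d$. By the PBW theorem, any $x$ with $\varphi(x)\in\hY_{\ge d}$ therefore lies in $\mathfrak I^d+\hbar\U$. Induction on $d$ gives $\varphi^{-1}(\hY_{\ge d})=\mathfrak I^d$, which proves (1).

By density, $\Delta'$ is coassociative. So $(\cJ_{1,23}\cJ_{23})^{-1}\cJ_{12,3}\cJ_{12}$ commutes with the iterated coproduct of $\hY$. It is a scalar by Lemma~\ref{lem:inv}, and the counit shows that it is $1$. This proves (2).

Finally, suppose that $D=\Theta'_\beta-(\varphi\otimes\varphi)\Theta_\beta$ is nonzero, with $\beta$ minimal. By \eqref{Theta}, $D$ commutes with all $E_i\otimes1$. Since $\cL^+$ is dense, Lemma~\ref{lem:inv} shows that the leading term of $D$ has scalar first factor. This is impossible because $\beta\ne0$. Hence (3) holds.\qed

From now on we identify $\U$ with $\varphi(\U)$.

\section{Proof of Theorem \ref{thm:coideal}}

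\subsection{The coproduct of $\bK$}
Put
\[
\wt R^{[m]}=(\psi\otimes\id)R^{[m]}(-u_1-u_2)=\cR^{\psi_m}(u_1+u_2-m).
\]
The regularized product of these factors is $\wt\bS=(\psi\otimes\id)\bS(-u_1-u_2)$, and it is symmetric in its tensor factors. By Lemma~\ref{lem:Yi}, $\cK^{(m)}$ commutes with $\g^{\theta_m}\supset\fm$. Hence $\bK$ commutes with $\fm$.

\begin{lem}\label{lem:Kcab}
We have
\begin{align}
\Ad(\sJ(0)^{-1})\Delta(\bK(u))&=\bK_2\wt\bS\bK_1\big|_{u_1=u_2=u},\label{Kcab}\\
\bS(u_1-u_2)\bK_2\wt\bS\bK_1&=\bK_1\wt\bS\bK_2\bS(u_1-u_2).\label{KRE}
\end{align}
\end{lem}
\begin{proof}
The operator $\sT_1$ sends $R^{[m]}(u_1-u_2)$, $\wt R^{[m]}$ and $K_1^{[m]}$ to $R^{[m+1]}(u_1-u_2)$, $\wt R^{[m-1]}$ and $K_1^{[m-2]}$. Applying $\sT_1^M$ to the reflection equation for $\cK^{(m+M)}$ gives
\begin{equation}\label{REM}
R^{[M]}\,K_2^{[m+M]}\wt R^{[m]}K_1^{[m-M]}=K_1^{[m-M]}\wt R^{[m]}K_2^{[m+M]}\,R^{[M]},
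\end{equation}
where $R^{[M]}$ has argument $u_1-u_2$. Let $P_M$ now be the regularized product over $m$ of $K_2^{[m+M]}\wt R^{[m]}K_1^{[m-M]}$. Its total residue $\hbar\Delta\kappa$ commutes with $R^{[M]}$. Apply \eqref{REM} to each triple, and then exchange the adjacent K-matrices, which lie in different tensor factors. This gives $P_{M+1}=\Ad(R^{[M]})P_M$.

Apply Lemma~\ref{lem:prod}(3) to $P_{-M}$. The residues at $-1,0,1$ are $\hbar\kappa_1,\hbar t^\theta,\hbar\kappa_2$, and they commute. With $y=|x+1|^{\hbar\kappa_1}|x|^{\hbar t^\theta}|x-1|^{\hbar\kappa_2}$, the normalized solutions are
\[
y_1=2^{-\hbar\kappa_2}y,\qquad y_2=y_\infty=y,\qquad y_3=2^{-\hbar\kappa_1}y.
\]
The powers of $2$ cancel, since $\kappa_1$ commutes with $\bK_2$ and $\kappa_2$ with $\bK_1$. We get
\[
P_{-M}\approx\Ad(M^{-\hbar t^\theta})(\bK_2)\cdot\Ad(M^{-\hbar(\kappa_1+\kappa_2)})(\wt\bS)\cdot\Ad(M^{-\hbar t^\theta})(\bK_1).
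\]
Now $\bK_1$ and $\bK_2$ commute with $t+t^\theta=2t_\fm$. Since $\bS$ commutes with $\Delta\kappa$, $\wt\bS$ commutes with $\kappa_1+\kappa_2+t$. So the right side equals $\Ad(M^{\hbar t})(\bK_2\wt\bS\bK_1)$. Letting $M\to\infty$ as in Lemma~\ref{lem:cabling}, we find
\[
P_0=\Ad(\sJ(u_1-u_2))(\bK_2\wt\bS\bK_1).
\]
At $u_1=u_2$ we have $P_0=\Delta(\bK)$ by \eqref{K}, which proves \eqref{Kcab}. The case $M=0$ of \eqref{REM} gives $\cR P_0=s_1(P_0)\cR$. Together with \eqref{Sfactor}, this proves \eqref{KRE}.
\end{proof}

\subsection{The Fourier coefficients of $\bK$ lie in $\U^+$}
The function $\bK$ is covariant and $\sT_1$-invariant. By Lemma~\ref{lem:prod}(2), it tends to $q^\kappa$ as $\operatorname{Im}u\to+\infty$. So for $\operatorname{Im}u>0$ we can define $\Upsilon_\beta\in\hY_\beta$ by
\[
q^{-\kappa}\bK(u)=\Upsilon(u)=1+\sum_{\nu(\beta)>0}\Upsilon_\beta\,e^{2\pi\ii\nu(\beta)u}.
\]
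We will show that this series is a quasi K-matrix. Each $\Upsilon_\beta$ with $\beta\ne0$ is divisible by $\hbar$ and commutes with $\fm$. Thus $\Upsilon_\beta\neq0$ implies $\theta\beta=-\beta$, and
\[
\Upsilon^k(u):=\Ad(q^{-t^\theta})(1\otimes\Upsilon(u))=\sum_\beta k_\beta\otimes\Upsilon_\beta\,e^{2\pi\ii\nu(\beta)u}.
\]
Put $\phi=\Ad(q^{-\kappa})\circ\psi$ and $\Xi(u)=\cF^{-1}q^{-t}\bS(u)\cF$. By Theorem~\ref{thm:bulk} and \eqref{Drinfeld}, the Fourier coefficients $\Xi_\gamma\in\U^-_{-\gamma}\otimes\U^+_\gamma$ are the weight components of $\Theta_X^{-1}\sum\Theta_\beta$. Hence
\begin{equation}\label{Xi}
\Xi_0=1,\qquad\Xi_\gamma=0\ \text{ if }\gamma\ne0=\nu(\gamma),\qquad\Xi_{\alpha_i}=(q_i-q_i^{-1})F_i\otimes E_i\ \text{ if }i\notin X.
\end{equation}
The element $\cF$ is fixed by $\psi\otimes\id$ and commutes with $\bK_a$, $\kappa_a$ and $\Upsilon^k$. Therefore
\begin{equation}\label{KS}
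\bK_2\wt\bS=q^{\Delta\kappa}\,\cF\;\Upsilon^k(u_2)\,(\phi\otimes\id)\Xi(-u_1-u_2)\;q^{-\kappa_1}\cF^{-1}.
\end{equation}
Substituting this in \eqref{Kcab} and taking weight components gives
\begin{equation}\label{DeltaUps}
\Delta'(\Upsilon_\beta)=\sum_{\beta'+(\gamma-\theta\gamma)+\beta''=\beta}(k_{\beta'}\otimes\Upsilon_{\beta'})\,(\phi\otimes\id)(\Xi_\gamma)\,(\Upsilon_{\beta''}\otimes1).
\end{equation}

\begin{lem}
We have $\Upsilon_\beta=0$ for $\beta\notin Q_+$, and $\Upsilon_\beta\in\U^+_\beta$ for $\beta\in Q_+$.
\end{lem}
\begin{proof}
Suppose that the first assertion fails, and choose $\beta\notin Q_+$ with $\Upsilon_\beta$ of least valuation. Since $\gamma-\theta\gamma\in Q_+$, each term of \eqref{DeltaUps} has $\beta'$ or $\beta''$ outside $Q_+$. So the leading term of $\Upsilon_\beta$ is primitive. As $\nu(\beta)>0$, this contradicts \eqref{prim}.

For the second assertion, fix $\beta\in Q_+$, $\beta\ne0$. Let $N$ be the module of all $x\in\hY_\beta$ such that $\Delta'(x)-k_\beta\otimes x$ is a convergent sum of elements of the spaces $\hY\otimes\U^+_\gamma$ with $\gamma\in Q_+$ and $\nu(\gamma)\le\nu(\beta)$. It contains $\U^+_\beta$. It is saturated, because the summands are weight components and each $\U^+_\gamma$ is saturated. By \eqref{DeltaUps}, \eqref{Xi} and induction on the height of $\beta$, it contains $\Upsilon_\beta$. So it suffices to show that $\bar x\in\rU(\cL^+)$ for every $x\in N$.

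The weight components of $\Delta\bar x-\bar x\otimes1-1\otimes\bar x$ have second factor in $\rU(\cL^+)$. This tensor is symmetric, so it lies in $\rU(\cL^+)^{\otimes2}$. Multiplying its factors in the symmetric algebra gives $\sum_{d\ge2}(2^d-2)\bar x_d$, where $\bar x_d$ is the component of $\bar x$ in $S^d$. Thus $\sum_{d\ge2}\bar x_d\in\rU(\cL^+)$. Finally, $\bar x_0=0$ and $\bar x_1\in\cL_\beta\subset\cL^+$.
\end{proof}

\subsection{The generators $B_i$}
For $i\notin X$ write $\Upsilon_{\alpha_i}=(q_i-q_i^{-1})\varsigma_iE_i$ with $\varsigma_i\in\Ch$. If $\varsigma_i\ne0$, then $\theta\alpha_i=-\alpha_i$ and $\phi(k_i)=k_i^{-1}$. Define
\[
B_i=F_i+\phi^{-1}(F_i)+\varsigma_ik_i^{-1},\qquad\text{so that}\qquad\phi(B_i)=F_i+\phi(F_i)+\varsigma_ik_i.
\]

\begin{lem}\label{lem:int}
We have $\bK(u)\,\sigma_u(B_i)=\sigma_u\psi(B_i)\,\bK(u)$. Equivalently, $\Upsilon B_i=\phi(B_i)\Upsilon$.
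\end{lem}
\begin{proof}
The functions $f(u_1,u_2)$ with $f\bK_1=\bK_1s_0(f)$ form an algebra containing $(\rU(\fm)\otimes\rU(\fl))[\![\hbar]\!]$. By \eqref{KRE}, this algebra contains $\bS(u_1-u_2)\bK_2\wt\bS$. By \eqref{KS}, that function equals
\[
q^{2t_\fm+\kappa_2}\cF\cdot\Ad(q^{\kappa_1})(H)\cdot\cF^{-1},\qquad H=\Xi(u_1-u_2)\,\Upsilon^k(u_2)\,(\phi\otimes\id)\Xi(-u_1-u_2).
\]
Hence the algebra contains $\Ad(q^{\kappa_1})H$. Expand $H$ in a Fourier series in $u_2$, for $\operatorname{Im}u_2>|\operatorname{Im}u_1|$. By \eqref{Xi}, the component whose second factor has weight $\alpha_i$ is
\[
(q_i-q_i^{-1})\,\sigma_{u_1}\phi(B_i)\otimes\sigma_{u_2}(E_i).
\]
Since $\Ad(q^\kappa)\phi=\psi$, we obtain $\sigma_u\psi(B_i)\bK=\bK\sigma_u(B_i)$.
\end{proof}

\begin{lem}
The elements $B_i$ have the form \eqref{Bi}, and $\Upsilon$ satisfies \eqref{quasiK}.
\end{lem}
\begin{proof}
Take the components of \eqref{DeltaUps} whose second factor has a simple root as its weight. By \eqref{ri} and \eqref{Xi}, they read
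\[
r_j(\Upsilon)=0\quad(j\in X),\qquad r_i(\Upsilon)k_i=(q_i-q_i^{-1})\big(\phi(F_i)+\varsigma_ik_i\big)\Upsilon\quad(i\notin X).
\]
So $\phi(F_i)\in\U^+k_i$. Together with Lemma~\ref{lem:int} and $[\Upsilon,\fm]=0$, this gives \eqref{quasiK}. Inserting the formula for $r_i(\Upsilon)$ and \eqref{ri} into $\Upsilon B_i=\phi(B_i)\Upsilon$, we get
\[
(q_i-q_i^{-1})\big(\phi^{-1}(F_i)k_i+\varsigma_i\big)=\Upsilon^{-1}k_i^{-1}\,{}_ir(\Upsilon)\,k_i.
\]
The right side is a series in $\U^+$ which is killed by $r_j$ for $j\in X$. Hence $\phi^{-1}(F_i)k_i$ lies in the saturated module
\[
N_i=\{x\in\U^+_{-\theta\alpha_i}\mid r_j(x)=0\text{ for all }j\in X\}.
\]
By \cite[38.1.6]{Lus93}, $Z_i$ also lies in $N_i$, since $T_j^{-1}Z_i\in\U^+$ for $j\in X$. Both elements have nonzero reduction, so it remains to see that $N_i$ has rank one.

Let $x\in N_i$. By coassociativity and the last property of the $r_j$ listed after \eqref{ri}, $\Delta'(x)$ has no component whose second factor has weight $\gamma\ne0$ with $\nu(\gamma)=0$. The weight $-\theta\alpha_i=w_X\alpha_{\tau i}$ involves only one simple root outside $X$, with coefficient one. By cocommutativity, $\bar x$ is therefore primitive. So it lies in the line $\cL_{-\theta\alpha_i}$.
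\end{proof}

\subsection{Completing the proof}
Let $\Ui_0$ be the closed subalgebra of $\U$ generated by $\rU(\fm)[\![\hbar]\!]$ and the $B_i$. By \eqref{K}, $\psi(K^{[m]}(-u))=K^{[-m]}(u)^{-1}$. Hence
\begin{equation}\label{Kfactor}
\bK(u)=\psi(\sj(-u))^{-1}\,\cK(u)\,\sj(u).
\end{equation}
The Taylor series of $\sj(u)$ and $\psi(\sj(-u))$ are $\sigma_u(\sj)$ and $\sigma_u\psi(\sj)$. Comparing with \eqref{eq:equalizer}, we see that for $y\in\hY$,
\[
\bK\,\sigma_u(y)=\sigma_u\psi(y)\,\bK\quad\Longleftrightarrow\quad\sj\,y\,\sj^{-1}\in\hYi.
\]
So $\Ui_0\subset\Ui$ by Lemma~\ref{lem:int}.

The algebra $\Ui$ is saturated. The reduction of any of its elements lies in $\rU(\cL)$, and its components are $\check\theta$-invariant in each position. Thus it lies in $\rU(\cL^{\check\theta})$. On the other hand, $\cL^{\check\theta}$ is generated by $\fm$ and the elements $\bar F_i+\check\theta\bar F_i$ \cite[Lemma~2.8]{Kol14}, so the reduction of $\Ui_0$ is all of $\rU(\cL^{\check\theta})$. Hence $\Ui=\Ui_0+\hbar\Ui$, and $\Ui=\Ui_0$ by completeness. This shows that $\Ui$ is an affine iquantum group, and it proves (3).

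Since $\cL^{\check\theta}$ is dense in the completion of $\fs$, $\varphi^\imath(\Ui)$ is dense in $\hYi$. Part (1) now follows from Theorem~\ref{thm:bulk}(1), because $\Ad(\sj)$ preserves $\hY_{\ge d}$.

The two identities in (2) follow directly from Theorem~\ref{thm:bulk}(2). It remains to show that $\cG$ lies in the saturated subalgebra $A=\hYi\otimes\hY$. Suppose that $\cG\in A+\hbar^nx$. For $b\in\Ui$, both $b'=\Delta\varphi^\imath(b)$ and $b''=(\varphi^\imath\otimes\varphi)\Delta(b)$ lie in $A$, and $b'\cG=\cG b''$. Hence $b'x-xb''\in A$. So $\bar x$ is $\fs$-invariant modulo the reduction of $A$, and $x\in A+\hbar\hY^{\otimes2}$ by Lemma~\ref{lem:inv}. Induction on $n$ gives $\cG\in A$.\qed

\section{Proof of Theorem \ref{thm:KD}}\label{sec:KD}

\subsection*{Step 1. Construction of $\Psi$}
Let $\wt R^{[m]}_{ab}$ depend on $u_a+u_b$, and let $R^{[m]}_{ab}$ have argument $u_a-u_b$. Define $K^{[m]}_{(0)}=1$ and
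\[
K^{[m]}_{(b)}=K_b^{[m]}\,\wt R^{[m]}_{b-1,b}\cdots\wt R^{[m]}_{1,b}\,K^{[m]}_{(b-1)},\qquad R^{[m]}_{(b)}=R^{[m]}_{1,b}\cdots R^{[m]}_{b-1,b}.
\]
These functions are covariant. On the diagonal they are the iterated coproducts of $K^{[m]}$ and of the first factor of $R^{[m]}$. Let $\sj_{(n)}$ and $\sJ_{(b)}$ be the regularized products of $K^{[m]}_{(n)}$ and $R^{[m]}_{(b)}$ over $m<0$. Let $\cF_{(b)}$ be obtained from $\cF$ by spreading its first factor over the positions $1,\dots,b-1$ with the coproduct. Put
\[
\Psi=\sj_{(n)}\cdot\sJ_{(n)}\cF_{(n)}\cdots\sJ_{(2)}\cF_{(2)}.
\]
By Lemma~\ref{lem:prod}(1), $\Psi^{\pm1}$ is meromorphic and has the required behavior on the chamber. It is covariant and holomorphic at $0$. Its value $\Psi(0)$ is the iterated coproduct of $\sj$ times the iterated twist, and the latter does not depend on the bracketing by Theorem~\ref{thm:bulk}(2).

\subsection*{Step 2. The identities \eqref{mono}}
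It suffices to check them on expansions at $u=0$. Write $\sigma=\sigma_{u_1}\otimes\dots\otimes\sigma_{u_n}$.

For $1\le a<n$ we have $\Psi(0)=y\,\cJ_{a,a+1}$, where $y$ lies in the image of the coproduct in the positions $a,a+1$. By \eqref{R1} and \eqref{Sfactor},
\[
\nabla_a\Psi=\sigma(y)\,s_a\big(\cR_{a,a+1}\,\sigma(\cJ_{a,a+1})\big)=\Psi\,\bR_{a,a+1}^{-1}.
\]
By Theorem~\ref{thm:coideal}(2), we also have $\Psi(0)=y'\,\sj_1$ with $y'\in\hYi\otimes\hY^{\otimes(n-1)}$. By \eqref{eq:equalizer} and \eqref{Kfactor},
\[
\nabla_0\Psi=\sigma(y')\,s_0\big(\cK_1\,\sj_1(u_1)\big)=\Psi\,\bK_1^{-1}.
\]

\subsection*{Step 3. The second boundary}
In this step we omit the superscript $[-1]$. Apply Steps 1 and 2 to the generic pair $(\theta_{-1},\theta_{-2})$, with K-matrices $\cK^{(-1)},\cK^{(-2)}$ and variables $u_a+\frac12$. This shifts the index of the $K^{[m]}$ by one, and leaves $g,\kappa,\cF,\bR$ and $\bK$ unchanged. Hence $\Psi'=K_{(n)}^{-1}\Psi$ satisfies \eqref{mono}, with $\nabla_0$ replaced by $\nabla_0'f=\rho_1(K_1f)$. Put
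\[
D=\nabla_{n-1}\cdots\nabla_1\nabla_0\nabla_1\cdots\nabla_{n-1},\qquad D'=\nabla_{n-1}\cdots\nabla_1\nabla'_0\nabla_1\cdots\nabla_{n-1}.
\]
The functions $\bK_a$ and $\bR_{ab}$ are invariant under all translations, and $\rho_1^{[0]}$ agrees with $\rho_1^{[-1]}$ on translation invariant functions. Therefore $D\Psi=\Psi C$ and $D'\Psi'=\Psi'C$ with the same function $C$.

Write $R=\cR_{1n}\cdots\cR_{n-1,n}$ and $\wt R=\wt R_{n-1,n}\cdots\wt R_{1n}$. Then $D'f=s_n(\wt RK_nRf)$, $s_n(R)=\wt R^{-1}$ and $s_n(K_n)=K_n^{-1}$. It follows that
\begin{align*}
\nabla_n(K_{(n)}f)&=R^{-1}K_{(n-1)}\,s_nf,\\
K_{(n)}D'f&=K_n\wt RK_{(n-1)}R^{-1}K_n^{-1}\wt R^{-1}\,s_nf.
\end{align*}
These agree because $RK_n\wt RK_{(n-1)}=K_{(n-1)}\wt RK_nR$. This last identity follows from \eqref{RE} by applying the iterated coproduct to the first factor and using covariance. Taking $f=\Psi'$, we obtain $\nabla_n\Psi=\Psi C=D\Psi$.

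\subsection*{Step 4. Conclusion}
Since $\nabla(\sT_n)=\nabla_nD$, we have $\nabla(\sT_n)\Psi=\Psi$. For a permutation $w$, \eqref{mono} shows that $\nabla(w)\Psi$ is $\Psi$ times a translation invariant function. So $\nabla(w)\Psi$ is also fixed by $\nabla(\sT_n)$, and \eqref{bqKZ} holds for all $a$.

If $\Psi_1$ is another solution with the stated properties, then $\Psi^{-1}\Psi_1$ is translation invariant. Hence it is entire. Since the powers of $g$ are bounded, each of its components is bounded by a power of $\log(2+|u|)$. So it is constant.\qed

\appendix

\section{Regularized products}\label{app:prod}

Let $\mathcal N$ be a finite-dimensional nilpotent algebra. A \emph{family} is a sequence
\[
a_m(x)=1+\sum_{p=1}^{D}a_{m,p}x^{-p}\qquad(m\in\mathbb Z),
\]
where each function $m\mapsto a_{m,p}$ is a finite sum of terms $\xi^mv$ with $|\xi|=1$ and $v\in\mathcal N$. Its \emph{residue} is the mean value of $a_{m,1}$. Modulo elements of degree greater than $D$, all products in this paper are built from families. Indeed, $g$ acts on $\Y$ semisimply with eigenvalues of modulus one, and finitely many elements of positive degree generate a finite-dimensional nilpotent algebra in the quotient.

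Let $a^1,\dots,a^r$ be families with residues $\varrho_1,\dots,\varrho_r$, let $\varrho=\sum\varrho_k$, and let $w\in\bC^r$. Put
\[
A_m=a^r_m(m+w_r)\cdots a^1_m(m+w_1),\qquad\Pi(m',m)=A_{m'-1}\cdots A_m,
\]
\[
\Pi(\infty,m)=\lim_{N\to\infty}N^{-\varrho}\,\Pi(N,m),\qquad\Pi(m,-\infty)=\lim_{N\to\infty}\Pi(m,-N)\,N^{\varrho}.
\]
The \emph{regularized product} is $\Pi=\Pi(\infty,0)\Pi(0,-\infty)$. We write $Z\approx Z'$ if $Z-Z'=O(M^{-\epsilon})$ as $M\to\infty$, for some $\epsilon>0$.

\begin{lem}\label{lem:prod}
\begin{enumerate}
\item The limits exist and are meromorphic in $w$, with no poles other than those of their factors. On the set where $|m+w_k|\ge1$ for all $k$ and all $m<0$, $\Pi(0,-\infty)^{\pm1}$ is bounded by a power of $\log(2+|w|)$, up to a constant.
\item If $r=1$, then $\Pi\to e^{\pi\ii\varrho}$ as $\operatorname{Im}w\to-\infty$ with $\operatorname{Re}w$ bounded.
\item Let $r\ge2$, fix $w_k\notin\mathbb Z$, and fix integers $x_1<\dots<x_r$. Let $\Pi_k$ be the regularized product of the $k$-th family alone. Let $\Pi^{(M)}$ be the regularized product obtained by replacing $m$ with $m-Mx_k$ in the $k$-th factor of $A_m$, for all $k$. Then
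\[
\Ad(M^\varrho)\Pi^{(M)}\approx(y_\infty^{-1}y_r)\,\Ad(M^{\varrho_r})(\Pi_r)\,(y_r^{-1}y_{r-1})\cdots\Ad(M^{\varrho_1})(\Pi_1)\,(y_1^{-1}y_\infty).
\]
Here $y_k\sim|x-x_k|^{\varrho_k}$ and $y_\infty\sim|x|^\varrho$ are the solutions of $y'=\sum_k\frac{\varrho_k}{x-x_k}y$ on the real intervals adjacent to $x_k$ and to $\pm\infty$. Each ratio is the constant computed on the interval where both solutions are defined.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal T(m',m)$ be the transport along $[m,m']$ for $y'=\sum_k\frac{\varrho_k}{x+w_k}y$. Suppose that $|x+w_k|\ge L\ge1$ on this interval, for all $k$. We first show that
\begin{equation}\label{est}
\Pi(m',m)-\mathcal T(m',m)=O\big(L^{-1}\log^c(2+m'-m)\big),
\end{equation}
uniformly in $w$ and under shifts of the index of each family.

There are bounded sequences $b^k_n$ with $b^k_{n+1}-b^k_n=a^k_{n,1}-\varrho_k$. Put $h_n=1+\sum_kb^k_n/(n+w_k)$ and $e_n=\sum_k|n+w_k|^{-2}$. Then
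\[
h_{n+1}^{-1}A_nh_n=1+\sum_k\frac{\varrho_k}{n+w_k}+O(e_n)=\mathcal T(n+1,n)+O(e_n).
\]
On the interval we have $\sum e_n=O(L^{-1})$, $h_n=1+O(L^{-1})$ and $\sum|n+w_k|^{-1}=O(\log(2+m'-m))$. Since $\mathcal N$ is nilpotent, the last bound shows that all partial products are bounded by a fixed power of this logarithm. Telescoping gives \eqref{est}. For large $L$, changing the $w_k$ in $\mathcal T$ by bounded amounts adds another $O(e_n)$ at each step, so \eqref{est} remains valid.

Let $N\ge(2+|w|)^2$ and $N\le N'\le2N$. By \eqref{est}, $N'^{-\varrho}\Pi(N',N)N^\varrho=1+O(N^{-1/3})$, and similarly on the negative side. These errors are summable over dyadic intervals. So the limits exist locally uniformly, and
\begin{equation}\label{tail}
\Pi(\infty,N)N^\varrho=1+O(N^{-1/3}),\qquad N^{-\varrho}\Pi(-N,-\infty)=1+O(N^{-1/3}).
\end{equation}
Taking $N$ of size $(2+|w|)^2$ and bounding the remaining finite product as above proves (1).

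For (2), put $M=|\operatorname{Im}w|$ and $N=\lfloor M^3\rfloor$. By \eqref{est} and \eqref{tail},
\[
\Pi\approx N^{-\varrho}\,\mathcal T(N,-N)N^\varrho=\exp\Big(\varrho\int_{-N}^N\frac{dx}{x+w}\Big)\approx e^{\pi\ii\varrho}.
\]

For (3), put $L=\lfloor\sqrt M\rfloor$ and $N=M^3$, and cut the product at the points $Mx_k\pm L$ and $\pm N$. Every piece is bounded by a power of $\log M$, so we may approximate the pieces separately.

On the piece around $Mx_k$, the other families contribute $O(L)$ factors of the form $1+O(M^{-1})$. By \eqref{tail}, this piece is $\approx L^{\varrho_k}\Pi_kL^{-\varrho_k}$. By \eqref{est} and a rescaling of $x$ by $M$, the piece between $Mx_k+L$ and $Mx_{k+1}-L$ is
\[
\approx(L/M)^{\varrho_{k+1}}\,y_{k+1}^{-1}y_k\,(L/M)^{-\varrho_k}.
\]
In the same way, the two outer parts, including their regularized tails, are $\approx M^{-\varrho}\,y_\infty^{-1}y_r\,(L/M)^{-\varrho_r}$ and $\approx(L/M)^{\varrho_1}\,y_1^{-1}y_\infty\,M^\varrho$. When the pieces are multiplied, the powers of $L$ cancel and we obtain (3).
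\end{proof}

\section{The identity involution}\label{app:id}

We construct the series of Proposition~\ref{prop:K} for $\theta=\id$ and $\hbar=1$, adapting the argument of \cite[\S4.1]{Reg26}.

Let $\iota$ be the anti-automorphism of the Yangian with $\iota(x)=-x$ and $\iota(J(x))=-J(x)$. It reverses the coproduct, and $\iota\otimes\iota$ fixes $\cR^\psi$ \cite[Lemmas~2.1 and~2.3]{Reg26}. Put $\iota_2(T)=(\iota\otimes\iota)(T_{21})$ and $\mathrm dy=\Delta y-y\otimes1-1\otimes y$, so that $\mathrm d\iota=\iota_2\mathrm d$. The second coalgebra cohomology of $\rU(\g[z])$ is $\Lambda^2\g[z]$, and $\iota_2$ acts on it by $-1$. By induction on the filtration degree, every $\iota_2$-invariant $2$-cocycle of the Yangian is therefore $\mathrm dy$ for an $\iota$-invariant $y$. If the cocycle is $\g$-invariant, we may take $y$ to be $\g$-invariant too.

Suppose that $\mathsf k_1,\dots,\mathsf k_{d-1}$ are invariant under $\g$ and $\iota$, and that they solve the first equation of \eqref{K} modulo $u^{-d}$. At the next order the equation reads $\mathrm d\mathsf k_d=T$, where $T$ is the coefficient of $u^{-d}$ in $\cK_2\cR^\psi\cK_1$, computed with $\mathsf k_d=0$. By \eqref{R2}, $T$ is a cocycle. It is invariant under $\iota_2$, and it is invariant under $\g$ because $\theta=\id$. So an invariant $\mathsf k_d$ exists, and the induction continues.

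A primitive $\g$-invariant element is zero, since its symbol lies in $\g[z]^\g=0$. Hence the $\g$-invariant solution is unique, and $\mathsf k_1=-\frac14\mu(\Omega)$. The series $\sigma_a\cK(u-a)$ and $\psi(\cK(-u))^{-1}$ are also $\g$-invariant solutions. This gives the other two equations of \eqref{K}.

\end{document}
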